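\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}\newcommand{\E}{\mathbb E}
\newcommand{\Ff}{\mathcal F}\newcommand{\Gg}{\mathcal G}
\newcommand{\Aa}{\mathcal A}\newcommand{\Bb}{\mathcal B}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Expectation Thresholds Beyond Independence: Explicit Covers for Unconditional Log-Concave Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the expectation threshold, the fractional expectation threshold and the true threshold of any norm agree up to a universal constant under every unconditional log-concave measure. Let $X$ have such a law, let $p\ge1$, and let $\sigma_p$ be the weak $p$-th moment of $X$. We show that
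\[
\{x:\|x\|>C(\E\|X\|+\sigma_p)\}
\]
is covered by half-spaces whose probabilities add up to at most $e^{-p}$.

This proves the Lata{\l}a--Wojtaszczyk conjecture on weak and strong moments for all unconditional log-concave vectors. The same tools prove the Sudakov minoration conjecture for these vectors. The proof combines a Harris-type inequality for dependent coordinates with a core-extracting argument driven by the cost of an optimal integral cover.
\end{abstract}

\section{Introduction}

Expectation thresholds measure how well a union bound can explain why an event is unlikely. An increasing family $\Ff\subseteq2^V$ is \emph{$p$-small} if some family $\Gg$ with $\sum_{G\in\Gg}p^{|G|}\le1/2$ has a member inside every $I\in\Ff$. The largest such $p$ is $q(\Ff)$. Allowing fractional weights gives $q_f(\Ff)$, and these two numbers bound the true threshold from below:
\[
q(\Ff)\le q_f(\Ff)\le p_c(\Ff).
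\]

For product measures these comparisons are now understood. Frankston, Kahn, Narayanan and Park \cite{FKNP}, and then Park and Pham \cite{PP}, showed that the gap to $p_c$ is at most logarithmic. Talagrand \cite{Tal10} conjectured that $q_f\le Cq$. Park \cite{Park} proved this up to a double logarithm, Fang and Wang \cite{FW} up to an iterated logarithm, and OpenAI \cite{OAI1} in full. Talagrand's related convexity problems were solved in \cite{HST,Li,OAI2}.

Talagrand's reason for asking was to understand suprema of random processes. If $X$ is Gaussian, his majorizing measure theorem shows that $\{\|x\|>C\,\E\|X\|\}$ is covered by half-spaces of total probability at most $1/2$; see \cite{TalBook}. He asked how generally large values of a supremum have such explicit witnesses. Bednorz and Lata{\l}a \cite{BL} settled the case of random signs, and Park and Pham \cite{PPsel} that of positive selector processes. These proofs all rely on independence.

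The main test class without independence consists of \emph{log-concave} vectors, those whose density has a concave logarithm. It includes the uniform distribution on any convex body. For a seminorm $\|\cdot\|$ on $\R^n$ with dual unit ball $T$, so that $\|x\|=\max_{t\in T}\ip tx$, put
\[
\sigma_p=\sup_{t\in T}\|\ip tX\|_{L_p}.
\]
The following two statements are the basic open problems about suprema in this class; see the survey \cite{LatSurvey}.

\begin{conjecture}\label{conj}
There is a universal constant $C$ such that every symmetric log-concave vector $X$ and every $p\ge1$ satisfy the following.
\begin{enumerate}
\item[(a)] \textup{(Weak and strong moments \cite{LW,Lat11}.)} For every seminorm,
\[
(\E\|X\|^p)^{1/p}\le C(\E\|X\|+\sigma_p).
\]
\item[(b)] \textup{(Sudakov minoration \cite{Lat14,MMP}.)} If $T$ is finite, $|T|\ge e^p$, and $\|\ip{s-t}X\|_{L_p}\ge A$ for all distinct $s,t\in T$, then
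\[
A\le C\,\E\max_{t\in T}\ip tX.
\]
\end{enumerate}
\end{conjecture}

For the Euclidean norm, part (a) is Paouris' theorem \cite{Paouris}. It holds for $\ell_r$-norms with a constant depending on $r$ \cite{LS}. Both parts hold when the coordinates are independent \cite{LW,Lat14}.

Call $X$ \emph{unconditional} if its law is unchanged when the sign of any coordinate is reversed. For such vectors Lata{\l}a proved both parts with a loss of order $\log n$ \cite{Lat11,Lat14}, and Bednorz \cite{Bed} treated further cases of (b). To our knowledge, neither part was known for all unconditional vectors with a constant independent of $n$.

\subsection{Our Main Results and Some Definitions}

\begin{definition}
A set $E\subseteq\R^n$ is \emph{$\epsilon$-small for $X$} if it is covered by countably many open half-spaces $H_k$ with $\sum_k\Pr(X\in H_k)\le\epsilon$. It is \emph{weakly $\epsilon$-small} if there are half-spaces $H_k$ and weights $\lambda_k\ge0$ with $\sum_k\lambda_k1_{H_k}\ge1_E$ and $\sum_k\lambda_k\Pr(X\in H_k)\le\epsilon$.
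\end{definition}

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that, for every unconditional log-concave vector $X$ in $\R^n$, every seminorm and every $p\ge1$, the set
\[
\{x:\|x\|>C(\E\|X\|+\sigma_p)\}
\]
is $e^{-p}$-small for $X$.
\end{theorem}

The seminorm need not be unconditional. Since $\sigma_1\le\E\|X\|$, the case $p=1$ is the exact analogue of Talagrand's Gaussian covering theorem.

Let $\tau(p)$, $\tau_f(p)$ and $\tau_c(p)$ be the infimum of those $z\ge0$ for which $\{\|x\|>z\}$ is, respectively, $e^{-p}$-small, weakly $e^{-p}$-small, or of probability at most $e^{-p}$. They play the roles of $q$, $q_f$ and $p_c$.

\begin{corollary}\label{cor:main}
In the setting of Theorem~\ref{thm:main}, the following hold with a universal constant $C$.
\begin{enumerate}
\item[(i)] $\tau_c(p)\le\tau_f(p)\le\tau(p)\le C\tau_c(p)$.
\item[(ii)] If $Y$ is any random vector with $\Pr(|\ip tY|>z)\le\Pr(|\ip tX|>z)$ for all $t$ and $z$, then
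\[
(\E\|Y\|^p)^{1/p}\le C(\E\|X\|+\sigma_p).
\]
\end{enumerate}
In particular, Conjecture~\ref{conj}(a) holds for unconditional vectors.
\end{corollary}

For these vectors, part (ii) also answers the question whether weak tail domination implies domination of norms, studied in \cite{Lat09}. The next result is proved in Appendix~\ref{app}.

\begin{theorem}\label{thm:sud}
Conjecture~\ref{conj}(b) holds for unconditional vectors.
\end{theorem}

\begin{remark}
We do not prove Conjecture~\ref{conj} for general log-concave vectors. Our argument uses the coordinatewise order throughout.
\end{remark}

The replacement for independence is Lemma~\ref{lem:plant}. It says that we can force some coordinates to be large while keeping the others in a prescribed down-set, dilated by $2$. A correlation inequality with a dilation was proved for Gaussian measure and symmetric convex sets in \cite{SSZ}. Ours concerns arbitrary down-sets and follows the usual proof of the Pr\'ekopa--Leindler inequality \cite{Gardner}.

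Our choice of cores is the one used for sunflowers and spread approximations \cite{ALWZ,KZ}. As in Fang and Wang \cite{FW}, the extraction is driven by an optimal covering cost; here that cost is integral. The packing step adapts the classical proof of dual Sudakov minoration by disjoint translates \cite{LT}.

Inequalities between vectors, absolute values, integer parts and the minimum $\wedge$ are taken coordinatewise. We write $\N=\{0,1,\dots\}$, $I(a)$ for the support of $a$, and $x_I$ for $x$ with its coordinates outside $I$ set to zero. A set $D\subseteq\R_+^n$ is a \emph{down-set} if $0\le x\le y\in D$ implies $x\in D$. The letter $C$ denotes universal constants.

We use the following published results. Here $\varepsilon$ is a vector of independent random signs, $G$ is a standard Gaussian vector, and $T$ is bounded.
\begin{enumerate}
\item[(F1)] \cite{BL} We have $T\subseteq T_1+T_2$, where $\sup_{T_1}\|t\|_1$ and $\E\sup_{T_2}\ip tG$ are at most $C\,\E\sup_T\ip t\varepsilon$.
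\item[(F2)] \cite{TalBook} There are sets $A_k\subseteq T$ with $|A_k|\le2^{2^k}$ and
\[
\sup_{t\in T}\sum_{k\ge0}2^{k/2}\operatorname{dist}_2(t,A_k)\le C\,\E\sup_T\ip tG.
\]
\item[(F3)] \cite[Section 4.2]{LT} If the $\phi_i$ are $1$-Lipschitz and $\phi_i(0)=0$, then $\E\sup_T\sum_i\varepsilon_i\phi_i(t_i)\le\E\sup_T\ip t\varepsilon$.
\item[(F4)] \cite{Borell} Let $X$ be symmetric and log-concave. If $\Pr(\|X\|>z)\le1/e$, then $\E\|X\|\le Cz$. For $\xi=\ip tX$ and $u,p\ge1$, we have $\Pr(|\xi|>uz)\le\Pr(|\xi|>z)^u$ and $\|\xi\|_{L_{up}}\le Cu\|\xi\|_{L_p}$.
\end{enumerate}

\section{The Planting Inequality}

Fix an unconditional log-concave vector $X$ and put $R=|X|$. Then $X$ has the law of $(\varepsilon_iR_i)_i$ with $\varepsilon$ independent of $R$. The density $\rho$ of $R$ on $\R_+^n$ is log-concave, is nonincreasing in each coordinate, and decays exponentially.

Our statements are invariant under rescaling coordinates. We may therefore assume that the nonincreasing density of each $R_i$ tends to $1$ at the origin. In particular $\E R_i\ge1/2$. Define
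\[
h(a)=-\log\Pr(R\ge a)\in[0,\infty]\qquad(a\in\R_+^n).
\]
This function is nondecreasing, vanishes at $0$, and is convex by Pr\'ekopa's theorem. Hence $h(Ka)\ge Kh(a)$ for $K\ge1$. Parts (i) and (ii) below go back to Bobkov and Nazarov \cite{BN}.

\begin{lemma}[Elementary bounds]\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[(i)] $h(a)\ge\|a\|_1$.
\item[(ii)] If $\|u\|_\infty\le1/2$, then $\E e^{\ip uX}\le\exp(\frac43\|u\|_2^2)$.
\item[(iii)] For $I\subseteq[n]$, $K>1$ and $\lambda\in(0,\infty]$,
\[
\Pr\bigl(h(\lfloor R_I/K\rfloor)\ge\lambda\bigr)\le2^{|I|}e^{-(K-1)\lambda}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The two-dimensional marginals of $R$ have bounded densities. Thus, as $s\downarrow0$,
\[
sh(a)\ge h(sa)\ge\Pr(R_i<sa_i\text{ for some }i)=s\|a\|_1+o(s).
\]
This proves (i). Integrating (i) gives $\E\prod_iR_i^{k_i}\le\prod_ik_i!$ for $k\in\N^n$. Expanding in power series,
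\[
\E e^{\ip uX}=\E\prod_i\cosh(u_iR_i)\le\prod_i(1-u_i^2)^{-1},
\]
which gives (ii). For (iii), sum the bound
\[
\Pr(R\ge Kv)\le e^{-Kh(v)}\le e^{-(K-1)\lambda}e^{-\|v\|_1}
\]
over all $v\in\N^I$ with $h(v)\ge\lambda$.
\end{proof}

\begin{lemma}[A Pr\'ekopa--Leindler inequality with a minimum]\label{lem:PL}
Let $f,g,\phi,\psi\ge0$ be bounded, exponentially decaying Borel functions on $\R_+^n$. Suppose that
\[
\phi(x\wedge2y)\,\psi\Bigl(\frac{x+y}2\Bigr)^4\ge f(x)^3g(y)^2\qquad\text{for all }x,y.
\]
Then $(\int\phi)(\int\psi)^4\ge(\int f)^3(\int g)^2$.
\end{lemma}

\begin{proof}
For $\alpha,\beta>0$ we have
\begin{equation}\label{eq:num}
\min(\alpha,2\beta)\Bigl(\frac{\alpha+\beta}2\Bigr)^4\ge\alpha^3\beta^2.
\end{equation}
For $\alpha\le2\beta$ this is the AM--GM inequality. For $\alpha>2\beta$ it follows from $(\alpha+\beta)^4\ge\frac{256}{27}\alpha^3\beta\ge8\alpha^3\beta$.

Let $n=1$, and assume that $\int f$ and $\int g$ are positive. Let $x(s)$ and $y(s)$, $0<s<1$, be the quantile functions of $f/\int f$ and $g/\int g$. They are strictly increasing, and almost everywhere
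\[
f(x(s))x'(s)=\textstyle\int f,\qquad g(y(s))y'(s)=\int g.
\]
The functions $z=x\wedge2y$ and $\bar z=(x+y)/2$ are strictly increasing, and $z'\ge\min(x',2y')$ almost everywhere. By change of variables, H\"older's inequality and \eqref{eq:num},
\begin{align*}
\Bigl(\int\phi\Bigr)^{1/5}\Bigl(\int\psi\Bigr)^{4/5}
&\ge\int_0^1\bigl(\phi(z)z'\bigr)^{1/5}\bigl(\psi(\bar z)\bar z'\bigr)^{4/5}\,ds\\
&\ge\int_0^1\bigl(f(x)x'\bigr)^{3/5}\bigl(g(y)y'\bigr)^{2/5}\,ds
=\Bigl(\int f\Bigr)^{3/5}\Bigl(\int g\Bigr)^{2/5}.
\end{align*}

For $n>1$, fix $x_n,y_n$ and apply the case $n-1$ to the sections of $f,g,\phi,\psi$ at $x_n$, $y_n$, $x_n\wedge2y_n$ and $(x_n+y_n)/2$. The integrals of the sections then satisfy the one-dimensional hypothesis, and the case $n=1$ finishes the proof.
\end{proof}

\begin{definition}
Let $Z$ be a random vector in $\R_+^n$, and let $H:\N^n\to[0,\infty]$ satisfy $H(a)\ge\|a\|_1$. We say that $Z$ \emph{admits planting at cost $H$} if, for every $a\in\N^n$ and every Borel down-set $D$,
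\begin{equation}\label{eq:plant}
\Pr\bigl(Z\ge a\text{ and }Z_{I(a)^c}\in2D\bigr)\ge e^{-H(a)}\Pr(Z\in D)^2.
\end{equation}
\end{definition}

\begin{lemma}[Planting]\label{lem:plant}
Let $0<\theta\le1$, and let $\delta_1,\dots,\delta_n$ be independent Bernoulli$(\theta)$ variables, independent of $R$. Then $\delta R=(\delta_iR_i)_i$ admits planting at cost $(3+\log(1/\theta))h$. In particular, $R$ admits planting at cost $3h$.
\end{lemma}

\begin{proof}
For a Borel down-set $D$, apply Lemma~\ref{lem:PL} to
\[
f(x)=\rho(x+a),\qquad g=\rho1_D,\qquad\phi=f1_{2D},\qquad\psi=\rho.
\]
If $y\in D$, then $x\wedge2y\in2D$, so $\phi(x\wedge2y)\ge f(x)$ by monotonicity of $\rho$. Also $\rho(\frac{x+y}2)^4\ge\rho(x)^2\rho(y)^2\ge f(x)^2g(y)^2$. The hypothesis therefore holds, and
\begin{equation}\label{eq:harris}
\Pr(R-a\in2D)\ge e^{-3h(a)}\Pr(R\in D)^2.
\end{equation}

Now let $a\in\N^n$ and $I=I(a)$. Condition on $\delta_{I^c}$ and apply \eqref{eq:harris} to the down-set $\{r:(\delta r)_{I^c}\in D\}$. Require in addition that $\delta_i=1$ for all $i\in I$. Averaging over $\delta_{I^c}$ and using Jensen's inequality, we find that the left side of \eqref{eq:plant} is at least
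\[
\theta^{|I|}e^{-3h(a)}\Pr\bigl((\delta R)_{I^c}\in D\bigr)^2\ge\theta^{|I|}e^{-3h(a)}\Pr(\delta R\in D)^2.
\]
Finally, $|I|\le\|a\|_1\le h(a)$.
\end{proof}

\section{The Core-Extracting Argument}

Put $L=20000$. The combinatorial part of the proof is the following statement.

\begin{theorem}\label{thm:pos}
Let $Z$ admit planting at cost $H$. Let $T\subseteq\R_+^n$ be bounded and nonempty, and put $P(x)=\sup_{t\in T}\ip tx$. Suppose that $p\ge1$ and $s>0$ satisfy
\[
\Pr(P(Z)\le s)\ge\tfrac12,\qquad P(a)\le s\ \text{ whenever }a\in\N^n,\ H(a)\le p.
\]
Then there is a finite $\Gg\subseteq\N^n$ with $\sum_{a\in\Gg}e^{-LH(a)}\le e^{-p}$ such that every $v\in\N^n$ with $P(v)>30s$ satisfies $v\ge a$ for some $a\in\Gg$.
\end{theorem}

We first encode the vectors to be covered as weighted sets. By Dickson's lemma, $\{v\in\N^n:P(v)>30s\}$ has finitely many minimal elements. For each of them choose $t\in T$ and $\kappa\in(0,1)$ with $\kappa\ip tv=30s$. For each $i$ with $t_iv_i>0$, form the \emph{atom} $(i,v_i,w_i)$, where $w_i$ is the largest integer power of $2$ not exceeding $\kappa t_iv_i$. The three entries are the \emph{position}, \emph{height} and \emph{weight} of the atom. Let $\omega$ be the set of atoms formed from $v$, and let $\Omega$ be the finite family of all these sets.

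For a subset $U$ of some $\omega$, let $w(U)$ be its total weight. Let $a(U)\in\N^n$ be its vector of heights, and let $I(U)$ be its set of positions. Then
\begin{equation}\label{eq:weights}
15s<w(\omega)\le30s,\qquad w(U)\le P(a(U)).
\end{equation}
We say that $y\in\R_+^n$ \emph{captures} $U$ if the atoms $(i,k,w)\in U$ with $2y_i\ge k$ have total weight at least $w(U)/2$.

For $\Aa\subseteq\Omega$, write $\Aa[U]=\{\omega\in\Aa:U\subseteq\omega\}$. Define the integral covering cost
\[
c(\Aa)=\min\Bigl\{\sum_{a\in\Gg}e^{-LH(a)}:\ \text{each }\omega\in\Aa\text{ has }a(\omega)\ge a\text{ for some }a\in\Gg\Bigr\}.
\]
This cost is monotone and subadditive, $c(\varnothing)=0$, and
\begin{equation}\label{eq:single}
c(\Aa[U])\le e^{-LH(a(U))}.
\end{equation}
Theorem~\ref{thm:pos} follows once we show that $c(\Omega)\le e^{-p}$.

\begin{definition}
Let $\Aa\subseteq\Omega[S]$. The pair $(S,\Aa)$ is \emph{$\pi$-spread} if $c(\Aa)>0$ and
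\[
c(\Aa[U])\le e^{-w(U)/\pi}c(\Aa)
\]
for every set $U$ of atoms disjoint from $S$.
\end{definition}

\begin{lemma}[A spread core]\label{lem:core}
Let $\Bb\subseteq\Omega[S]$ with $c(\Bb)>0$, and let $\pi>0$. There is a set $U$ disjoint from $S$ such that $(S\cup U,\Bb[U])$ is $\pi$-spread and $c(\Bb[U])\ge e^{-w(U)/\pi}c(\Bb)$.
\end{lemma}

\begin{proof}
Choose $U$ maximizing $e^{w(U)/\pi}c(\Bb[U])$. Comparing with the supersets of $U$ gives the first assertion. Comparing with $\varnothing$ gives the second.
\end{proof}

In each round we enlarge the core and shrink a set $B$ of outcomes of $Z$. Either the new part of the core is light, or every remaining outcome captures it.

\begin{lemma}[One round]\label{lem:round}
Let $\pi$ be a power of $2$ and let $M\ge200$. Suppose that $(S,\Aa)$ is $\pi$-spread, that $B$ is Borel, and that
\begin{equation}\label{eq:inv}
c(\Aa)\ge e^{-16M},\qquad\Pr(Z\in B)\ge e^{-M/10}.
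\end{equation}
Then there are a set $U$ disjoint from $S$, a family $\Aa'\subseteq\Aa[U]$ and a Borel set $B'\subseteq B$ with the following properties.
\begin{enumerate}
\item[(i)] The pair $(S\cup U,\Aa')$ is $(\pi/16)$-spread.
\item[(ii)] The bounds \eqref{eq:inv} hold for $\Aa'$, $B'$ and $M'=M+1+w(U)/\pi$.
\item[(iii)] Either $w(U)\le4M\pi$, or every $y\in B'$ captures $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Candidate cores.}
Apply Lemma~\ref{lem:core} to $\Aa$ with parameter $\pi/16$, remove the resulting subfamily, and repeat on what remains. Stop when the remainder has cost at most $c(\Aa)/2$. This produces candidates $(U,\Aa_U)$, each satisfying (i) and
\begin{equation}\label{eq:cand}
c(\Aa_U)\ge\tfrac12e^{-16w(U)/\pi}c(\Aa)\ge e^{-16(M+1+w(U)/\pi)}.
\end{equation}
By subadditivity, the union of the families $\Aa_U$ has cost at least $c(\Aa)/2$. If some candidate has $w(U)\le4M\pi$, take it with $B'=B$. Assume from now on that none does.

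Group the candidates by the value of $q=\lfloor w(U)/\pi\rfloor$. Since $\sum_{q\ge0}(q+1)^{-2}<2$, the union of the families in some group has cost at least $c(\Aa)/(4(q+1)^2)$. Keep only this group. We have $q\ge3M\ge600$. By \eqref{eq:single} and \eqref{eq:cand}, each of its candidates satisfies $LH(a(U))\le32q$. Hence
\begin{equation}\label{eq:cheap}
|I(U)|\le\|a(U)\|_1\le H(a(U))\le q/100.
\end{equation}

\textbf{A separated subfamily.}
Say that $U'$ \emph{overlaps} $U$ if the atoms of $U'$ with positions in $I(U)$ have total weight at least $w(U')/2$. In that case, discard from these atoms those of weight less than $\pi$. By \eqref{eq:cheap}, the set $U''$ that remains has weight at least $0.49q\pi$, and its heights add up to at most $q/100$.

Fix $U$ and sum over all possible $U''$. Since $(S,\Aa)$ is $\pi$-spread, the union of the families $\Aa_{U'}$ with $U'$ overlapping $U$ has cost at most
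\begin{align*}
c(\Aa)\sum_{U''}e^{-w(U'')/\pi}
&\le c(\Aa)\,e^{-0.245q}\,e^{q/100}\Bigl(1+\sum_{k\ge1}\sum_{j\ge0}e^{-k-2^j/2}\Bigr)^{|I(U)|}\\
&\le c(\Aa)\,e^{-q/5}.
\end{align*}
In the last step we used that the bracket is less than $e$.

Take a maximal sequence $U_1,U_2,\dots$ of candidates in which no term overlaps an earlier one. Every candidate in the group overlaps some term. The length of the sequence is therefore at least $e^{q/5}/(4(q+1)^2)\ge2e^{q/6}$. Keep its first $N=\lceil e^{q/6}\rceil$ terms.

\textbf{Most outcomes capture many cores.}
Let $D$ be the set of $y\in\R_+^n$ that capture at most $\sqrt N$ of $U_1,\dots,U_N$. This is a Borel down-set. Put
\[
E_i=\{z:z\ge a(U_i),\ z_{I(U_i)^c}\in2D\}.
\]
By \eqref{eq:plant} and \eqref{eq:cheap}, $\Pr(Z\in E_i)\ge e^{-q/100}\Pr(Z\in D)^2$.

Suppose that $i$ is the first index with $z\in E_i$, and put $y=\frac12z_{I(U_i)^c}\in D$. If $z\in E_j$ for some $j>i$, then $z\ge a(U_j)$ and $U_j$ does not overlap $U_i$. Hence $y$ captures $U_j$. It follows that each point lies in at most $1+\sqrt N$ of the sets $E_i$, so
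\[
\Pr(Z\in D)^2\le\frac{2e^{q/100}}{\sqrt N}\le\frac14e^{-q/15}.
\]
On the other hand, $\Pr(Z\in B)\ge e^{-M/10}\ge e^{-q/30}$. Thus $B\setminus D$ carries at least half the probability of $B$.

Each point of $B\setminus D$ captures more than $\sqrt N$ of the $N$ cores. So for some $j$, the set $B'$ of points of $B$ that capture $U_j$ satisfies
\[
\Pr(Z\in B')\ge\frac{\Pr(Z\in B)}{2\sqrt N}\ge e^{-q/10}\Pr(Z\in B).
\]
Take $U=U_j$ and $\Aa'=\Aa_{U_j}$. Since $q\le w(U)/\pi$, property (ii) follows from the last display and \eqref{eq:cand}.
\end{proof}

\section{Iteration and the Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Suppose that $c(\Omega)>e^{-p}$. Put $M_0=200p$, and let $\pi_0$ be the power of $2$ with $s/2<M_0\pi_0\le s$. Lemma~\ref{lem:core} gives a $\pi_0$-spread pair $(S_0,\Aa_0)$ with $\Aa_0=\Omega[S_0]$ and
\[
c(\Aa_0)\ge e^{-p-w(S_0)/\pi_0}.
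\]
Since $w(S_0)\le30s$, this is at least $e^{-12001p}$. By \eqref{eq:single}, $H(a(S_0))\le p$. Then \eqref{eq:weights} and the hypothesis on $s$ give $w(S_0)\le s$. This improves the cost bound to $c(\Aa_0)\ge e^{-401p}$. Hence \eqref{eq:inv} holds with $M=M_0$ and $B_0=\{y:P(y)\le s\}$.

Apply Lemma~\ref{lem:round} repeatedly. We obtain disjoint sets $U_0,U_1,\dots$, decreasing sets $B_j$ of positive probability, and $\pi_j$-spread pairs $(S_j,\Aa_j)$, where
\[
S_{j+1}=S_j\cup U_j,\qquad\pi_j=16^{-j}\pi_0,\qquad M_j=M_0+j+\sum_{i<j}\frac{w(U_i)}{\pi_i}.
\]
There are only finitely many atoms. So for some large $J$, spreadness shows that the members of $\Aa_J$ containing an atom outside $S_J$ have total cost less than $c(\Aa_J)$. Therefore $S_J$ itself belongs to $\Omega$. Let $t\in T$ be a vector used to construct it, and fix $y\in B_J$.

Put $\Lambda=\sum_{j<J}w(U_j)$. An atom $(i,k,w)\in S_J$ with $2y_i\ge k$ has $w\le2t_iy_i$. The sets $U_j$ captured by $y$ therefore have total weight at most $4\ip ty\le4s$. By Lemma~\ref{lem:round}(iii), the other sets $U_j$ have total weight at most
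\[
4\sum_{j<J}M_j\pi_j\le4\Bigl(\frac{16}{15}M_0\pi_0+\frac{16}{225}\pi_0+\frac\Lambda{15}\Bigr)\le4.3s+\frac4{15}\Lambda.
\]
Thus $\Lambda\le12s$ and $w(S_J)\le13s$. This contradicts \eqref{eq:weights}.
\end{proof}

Three more lemmas take us from Theorem~\ref{thm:pos} to arbitrary seminorms. The first replaces the integer witnesses by half-spaces.

\begin{lemma}[From orthants to half-spaces]\label{lem:half}
For $a\in\N^n\setminus\{0\}$ and $K>3$, the set $\{x:|x|\ge3Ka\}$ is $e^{-(K-3)h(a)}$-small for $X$.
\end{lemma}

\begin{proof}
Let $I=I(a)$. In $\R_+^I$, the convex sets $\{z:h(z)<h(a)\}$ and $\{z:z\ge a\}$ are nonempty and disjoint. Separating them gives $\eta\in\R_+^I$ with $\ip\eta a=1$ and $\ip\eta z\le1$ whenever $h(z)<h(a)$. Since $a_i\ge1$ on $I$, we also have $\|\eta\|_1\le1$.

If $\ip\eta R>2K$, then $\ip\eta{\lfloor R_I/K\rfloor}>1$, and so $h(\lfloor R_I/K\rfloor)\ge h(a)$. The $2^{|I|}$ half-spaces $\{x:\sum_{i\in I}\pm\eta_ix_i>2K\}$ cover the given set. By Lemma~\ref{lem:basic}(iii), their total probability is at most $4^{|I|}e^{-(K-1)h(a)}$. Now use $|I|\le h(a)$.
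\end{proof}

For independent coordinates, the next lemma is the Gin\'e--Zinn inequality; see \cite{TalBook}. Its usual proof symmetrizes each $R_i$ separately, which we cannot do. We apply Theorem~\ref{thm:pos} to a thinned vector instead.

\begin{lemma}[Removing the signs]\label{lem:GZ}
Let $T'\subseteq\R^n$ be nonempty, with $\|t\|_1\le b$ on $T'$. Put $P(r)=\sup_{t\in T'}\ip{|t|}r$. Then
\[
\E P(R)\le C\Bigl(b+\E\sup_{t\in T'}\ip tX\Bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $T'\ne\{0\}$. Let $\delta$ be as in Lemma~\ref{lem:plant} and put $\gamma=3+\log(1/\theta)$. Apply Theorem~\ref{thm:pos} with $Z=\delta R$, $H=\gamma h$, $p=1$ and $s=2\E P(\delta R)$. The hypothesis holds because $H(a)\le1$ forces $a=0$.

Let $u\ge1$ and $K=uL\gamma$. The resulting cover gives
\[
\Pr\bigl(P(\lfloor R/K\rfloor)>30s\bigr)\le\sum_{a\in\Gg}e^{-uL\gamma h(a)}\le e^{-u}.
\]
Since $P(R)\le K(P(\lfloor R/K\rfloor)+b)$, integration in $u$ yields
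\begin{equation}\label{eq:thin1}
\E P(R)\le2L\gamma\bigl(60\,\E P(\delta R)+b\bigr).
\end{equation}

Next condition on $R$ and symmetrize the independent variables $\delta_i$. Applying (F3) with $\phi_i(x)=\delta_i|x|$, we obtain
\begin{equation}\label{eq:thin2}
\E P(\delta R)-\theta\,\E P(R)\le2\,\E\sup_{T'}\sum_i\varepsilon_i\delta_i|t_i|R_i\le2\,\E\sup_{T'}\ip tX.
\end{equation}
Since $\theta\gamma\to0$ as $\theta\to0$, we can fix a universal $\theta$ with $120L\gamma\theta\le1/2$. Substituting \eqref{eq:thin2} into \eqref{eq:thin1} proves the lemma.
\end{proof}

\begin{lemma}[Decomposition]\label{lem:dec}
Let $T$ be the dual unit ball of a seminorm, let $m=\E\|X\|$, and let $p\ge1$. There are a number $b\le Cm$ and sets $T_0,T',W$ with
\[
T\subseteq T_0+T'+bW
\]
and the following properties.
\begin{enumerate}
\item[(i)] $T_0\subseteq T$ and $|T_0|\le4^p$.
\item[(ii)] $W$ is symmetric. For $Q(x)=\sup_W\ip ux$, the set $\{Q>12\}$ is $e^{-3p}$-small, and $\|Q(X)\|_{L_p}\le C$.
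\item[(iii)] Every $t\in T'$ has $\|t\|_1\le b$ and $\|\ip tX\|_{L_p}\le2\sigma_p+Cm$. Moreover, $P(r)=\sup_{T'}\ip{|t|}r$ satisfies $\E P(R)\le Cm$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Jensen's inequality, (F3) and $\E R_i\ge1/2$, we have $\E\sup_T\ip t\varepsilon\le2m$. Use (F1) to write each $t\in T$ as $t_1+t_2$, and apply (F2) to $T_2$. Let $\nu_k(t)$ be a point of $A_k$ nearest to $t_2$, and let $k_0\ge0$ be least with $2^{k_0}\ge p$. Then
\[
t_2-\nu_{k_0}(t)=\sum_{k>k_0}\bigl(\nu_k(t)-\nu_{k-1}(t)\bigr),\qquad
\sum_{k>k_0}2^{k/2}\|\nu_k(t)-\nu_{k-1}(t)\|_2\le Cm.
\]

At level $k$ there are at most $2^{2^{k+1}}$ nonzero increments. Rescale each one to a vector $u$ with $\|u\|_2=2^{-k/2}$. Write $u=u'+u''$, where $u'$ keeps the coordinates of absolute value at most $2^{-k}$. Then $\|u''\|_1\le2^k\|u\|_2^2=1$. Let $W$ be the closed convex hull of $0$ and all the vectors $\pm u'$. With $B_1$ the unit ball of $\ell_1^n$, we have
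\[
t-\nu_{k_0}(t)\in Cm(B_1+W)\qquad(t\in T).
\]

Lemma~\ref{lem:basic}(ii), applied to $2^{k-1}u'$, gives $\Pr(\ip{u'}X>z)\le\exp(2^k/3-2^{k-1}z)$. For $z\ge10$, the half-spaces $\{\ip{\pm u'}x>z\}$ therefore have total probability at most
\[
\sum_{k>k_0}\exp\bigl(2^k(2+\tfrac13-\tfrac z2)\bigr)\le e^{-pz/4}.
\]
They cover $\{Q>z\}$, which proves (ii).

Form $T_0$ by choosing one point of $T$ for each value taken by $\nu_{k_0}$. This gives (i). Each $t\in T$ differs from its representative by an element of $b(B_1+W)$, with $b=Cm$. The required inclusion thus holds for
\[
T'=bB_1\cap(2T+bW).
\]
By (ii), we have $\|\ip tX\|_{L_p}\le2\sigma_p+Cm$ on $T'$, and $\E\sup_{T'}\ip tX\le Cm$. Lemma~\ref{lem:GZ} completes the proof of (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that the seminorm is nonzero. With the notation of Lemma~\ref{lem:dec},
\begin{equation}\label{eq:three}
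\|x\|\le\max_{t\in T_0}\ip tx+bQ(x)+P(|x|).
\end{equation}

\textbf{The first two terms.}
By Markov's inequality, the half-spaces $\{\ip tx>e^5\sigma_p\}$ with $t\in T_0$ have total probability at most $4^pe^{-5p}\le e^{-3p}$. The set $\{bQ>12b\}$ is $e^{-3p}$-small by Lemma~\ref{lem:dec}(ii).

\textbf{The positive term.}
Let $t\in T'$, and let $a\in\N^n$ satisfy $3h(a)\le p$. Consider the event that $R\ge a$, that $t_iX_i\ge0$ for all $i\in I(a)$, and that $\sum_{i\notin I(a)}t_iX_i\ge0$. Its probability is at least $e^{-h(a)}2^{-|I(a)|-1}\ge e^{-2p}$. On this event $\ip tX\ge\ip{|t|}a$, so
\[
\ip{|t|}a\le e^2\|\ip tX\|_{L_p}.
\]
By Lemma~\ref{lem:dec}(iii), Theorem~\ref{thm:pos} therefore applies with $Z=R$, $H=3h$ and $s=C(m+\sigma_p)$. Let $\Gg$ be the resulting cover. It does not contain $0$, since its cost is less than $1$.

Put $K=9L+3$. If $P(|x|)>3K(30s+b)$, then $P(\lfloor|x|/(3K)\rfloor)>30s$. Hence $|x|\ge3Ka$ for some $a\in\Gg$. By Lemma~\ref{lem:half}, the set of such $x$ is covered by half-spaces of total probability at most
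\[
\sum_{a\in\Gg}e^{-9Lh(a)}\le\Bigl(\sum_{a\in\Gg}e^{-3Lh(a)}\Bigr)^3\le e^{-3p}.
\]

By \eqref{eq:three}, the three families together cover $\{\|x\|>C(m+\sigma_p)\}$ for a universal $C$. Their total probability is at most $3e^{-3p}\le e^{-p}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first two inequalities in (i) are immediate. Suppose that $\Pr(\|X\|>z)\le e^{-p}$. By (F4), $\E\|X\|\le Cz$, and $\Pr(|\ip tX|>uz)\le e^{-up}$ for $t\in T$ and $u\ge1$. Hence $\sigma_p\le Cz$. Theorem~\ref{thm:main} now gives $\tau(p)\le Cz$.

For (ii), a half-space of $X$-probability less than $1/2$ has the form $\{\ip tx>z\}$ with $z>0$. Its $Y$-probability is thus at most twice its $X$-probability. Apply Theorem~\ref{thm:main} at level $up$, and use $\sigma_{up}\le Cu\sigma_p$ from (F4). We get
\[
\Pr\bigl(\|Y\|>Cu(\E\|X\|+\sigma_p)\bigr)\le2e^{-up}\qquad(u\ge1).
\]
Integration gives (ii), and $Y=X$ gives Conjecture~\ref{conj}(a).
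\end{proof}

\section*{Statement on AI Usage}
The arguments and the text of this paper were produced by an AI system. They have not been checked by a human referee.

\appendix
\section{Sudakov minoration}\label{app}

Write $d_p(s,t)=\|\ip{s-t}X\|_{L_p}$. We show that the dual unit ball of any seminorm is covered by $e^{Cp}$ balls of $d_p$-radius $C\,\E\|X\|$. We need a counting lemma, which is a variant of Shearer's entropy inequality.

\begin{lemma}[Counting fractionally covered sets]\label{lem:count}
Let $\mathcal P$ be a nonempty family of subsets of $[n]$ that is closed under taking subsets. Let $\mathcal J$ be a family of sets of size at most $p$. Suppose that for each $J\in\mathcal J$ there is a random member of $\mathcal P$ that contains each $i\in J$ with probability at least $1/2$. Then $|\mathcal J|\le e^p|\mathcal P|^2$.
\end{lemma}

\begin{proof}
Let $J$ be uniform in $\mathcal J$, and put $\alpha_i=\Pr(i\in J\mid J\cap[i-1])$. The chain rule for entropy and the inequality $-(1-\alpha)\log(1-\alpha)\le\alpha$ give
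\[
\log|\mathcal J|\le\E\sum_{i\in J}\log\frac1{\alpha_i}+\E|J|.
\]
By the hypothesis on $J$, the sum inside the first expectation is at most
\[
2\max_{F\in\mathcal P,\,F\subseteq J}\ \sum_{i\in F}\log\frac1{\alpha_i}.
\]
For fixed $F$, successive conditioning shows that $\E[1_{\{F\subseteq J\}}\prod_{i\in F}\alpha_i^{-1}]\le1$. By Jensen's inequality, the expected maximum is at most $\log|\mathcal P|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sud}]
Fix a nonzero seminorm and use the notation of Lemma~\ref{lem:dec}. The set $T_0$ has at most $4^p$ points, and $bW$ has $d_p$-radius at most $Cm$. To prove the covering statement it is therefore enough to cover $T'$.

\textbf{Discretization.}
For $t\in T'$, obtain $\hat t$ by rounding each coordinate toward zero to a multiple of $b/p$. Then $|I(\hat t)|\le p$. Also $\|t-\hat t\|_\infty\le b/p$ and $\|t-\hat t\|_2^2\le b^2/p$. Lemma~\ref{lem:basic}(ii), applied to $\pm\frac p{2b}(t-\hat t)$, gives $d_p(t,\hat t)\le Cb$.

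\textbf{A net of supports.}
Let $\mathcal Z=\{a\in\N^n:h(a)\le p\}$, a finite set. Put $s=2\E P(R)\le Cm$ and $D=\{y:P(y)\le s\}$. By Lemma~\ref{lem:plant}, each of the sets
\[
E_a=\{z:z\ge a,\ z_{I(a)^c}\in2D\}\qquad(a\in\mathcal Z)
\]
has $R$-probability at least $e^{-3p}/4$. Choose a maximal $\mathcal N\subseteq\mathcal Z$ whose sets $E_a$ are pairwise disjoint. Then $|\mathcal N|\le4e^{3p}$. For each $a\in\mathcal Z$ there is $a'\in\mathcal N$ such that $E_a$ meets $E_{a'}$, and this implies $P(a_{I(a')^c})\le2s$.

\textbf{One support for each $t$.}
If $z$ lies in the convex hull of $\mathcal Z$, then $\lfloor z\rfloor\in\mathcal Z$. So some $a'\in\mathcal N$ satisfies $\sum_{i\notin I(a')}|\hat t_i|z_i\le2s+b$. By the minimax theorem, for each $t$ there is a random $a'\in\mathcal N$ with
\[
\sum_i\Pr(i\notin I(a'))\,|\hat t_i|\,a_i\le2s+b\qquad\text{for all }a\in\mathcal Z.
\]
Put
\[
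J(t)=\{i\in I(\hat t):\Pr(i\in I(a'))\ge1/2\},\qquad u=\hat t-\hat t_{J(t)}.
\]
Then $\ip{|u|}a\le4s+2b$ for all $a\in\mathcal Z$. Since $|I(u)|\le p$ and $\|u\|_1\le b$, Lemma~\ref{lem:basic}(iii) gives
\[
\Pr\bigl(|\ip uX|>K(4s+3b)\bigr)\le2^pe^{-(K-1)p}\qquad(K>1).
\]
Hence $d_p(t,\hat t_{J(t)})\le Cm$.

\textbf{Counting.}
Let $\mathcal P$ consist of all subsets of the supports of members of $\mathcal N$. Then $|\mathcal P|\le2^p\cdot4e^{3p}$. By Lemma~\ref{lem:count}, $J(t)$ takes at most $e^{Cp}$ values. Given $J(t)$, the vector $(p/b)\hat t_{J(t)}$ is an integer vector with at most $p$ prescribed positions and $\ell_1$-norm at most $p$. There are at most $8^p$ such vectors. This proves the covering statement: for a universal $C_1$, the dual unit ball is covered by $e^{C_1p}$ balls of $d_p$-radius $Cm$.

Finally, let $T$ and $A$ be as in Conjecture~\ref{conj}(b). Use the seminorm $\|x\|=\max_{t,t'\in T}\ip{t-t'}x$. Its dual unit ball contains a translate of $T$, and $m=2\,\E\max_T\ip tX$.

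If $p\ge2C_1$, apply the covering statement at level $p'=p/(2C_1)$. Since $|T|>e^{C_1p'}$, two distinct points of $T$ are at $d_{p'}$-distance at most $2Cm$. By (F4), their $d_p$-distance is at most a universal multiple of $m$. If $p<2C_1$, then (F4) gives $A\le C\,\E|\ip{t-t'}X|\le Cm$ for any distinct $t,t'\in T$. In both cases $A\le C\,\E\max_T\ip tX$.
\end{proof}

\end{document}
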